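# Power savings, exponential mixing and Poincaré series for Green metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Green metric of a finitely supported symmetric random walk on a hyperbolic group. For nearest neighbour walks on planar Cayley graphs of cocompact Fuchsian groups, such as simple random walk on a surface group, we prove an orbital counting theorem with a power saving and exponential mixing for the coding of the Mineyev flow. No condition on the weights is needed. For every such walk on every non-elementary hyperbolic group, planar or not, we show that the Poincaré series is meromorphic on the whole complex plane. The main tools are a Dolgopyat estimate that uses no smooth structure and a separation estimate for pairs of loop-erased paths.

## 1. Introduction

Let $\Gamma$ be a non-elementary hyperbolic group with identity $o$. By a *walk* we mean a finitely supported symmetric probability measure $\mu$ whose support generates $\Gamma$. Its Green function and Green metric are
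$$G(x,y)=\sum_{n\ge0}\mu^{*n}(x^{-1}y),\qquad d(x,y)=-\log\frac{G(x,y)}{G(o,o)}.$$
Thus $e^{-d(o,x)}$ is the probability that the walk ever visits $x$. The orbital counting problem concerns
$$N(T)=\#\{x\in\Gamma:d(o,x)<T\},$$
whose behaviour is governed by the Poincaré series $\eta(s)=\sum_x e^{-sd(o,x)}$.

For metrics of Riemannian origin much is known. On closed negatively curved surfaces, Pollicott and Sharp [PS] obtained a power saving in the count from Dolgopyat's estimates [Do]. Dang and Rivière [DR] continued Poincaré series meromorphically to $\mathbb C$. Exponential mixing is also known for flows associated to Anosov representations [DMS, CS]. All of these results rely on a smooth structure.

A Green metric comes with no such structure. It is strongly hyperbolic [NS], which makes its Busemann cocycle Hölder continuous. Even on a Fuchsian group it is not roughly similar to the hyperbolic metric, since the hitting measure is singular [Bé, KT]. The closest earlier work is due to Cantrell [Ca]. He proved that $N(T)\sim Ce^T$ when $\Gamma$ is not virtually free, and continued $\eta$ to a neighbourhood of $\{\operatorname{Re}s\ge1\}$. Under a Diophantine hypothesis on two translation lengths he obtained a relative error $O(T^{-\kappa})$. To our knowledge, no power saving was known for any walk on a group that is not virtually free.

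Call a walk *planar* if $\Gamma$ acts properly and cocompactly by isometries on $\mathbb H^2$, and the Cayley graph defined by the support of $\mu$ can be drawn equivariantly in $\mathbb H^2$ without crossings. For example, the support may be the set of side pairings of any compact fundamental polygon, with arbitrary positive symmetric weights. This includes simple random walk on a surface group with its standard generators.

**Theorem 1.1.** *For every planar walk there are $C,\kappa>0$ such that*
$$N(T)=Ce^{T}\big(1+O(e^{-\kappa T})\big)\qquad\text{as }T\to\infty.$$

Our second result describes the domain of the Poincaré series. Its first part has no planarity hypothesis.

**Theorem 1.2.**

1. *For every walk on every non-elementary hyperbolic group, $\eta$ extends to a meromorphic function on $\mathbb C$.*
2. *If the walk is planar, there is $\varepsilon>0$ such that the only pole of $\eta$ in $\{\operatorname{Re}s>1-\varepsilon\}$ is a simple pole at $1$. In this half-plane $\eta$ grows at most polynomially in $|\operatorname{Im}s|$.*

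The planar statements follow from a criterion that applies to all hyperbolic groups. Let $\mathcal D_\Gamma$ be the set of left-invariant hyperbolic metrics on $\Gamma$ that are quasi-isometric to a word metric. In Definition 2.1 we call a component of a Cannon coding *regular* if its cross ratios decay at a controlled rate, both from above and from below.

**Theorem 1.3.** *Let $d\in\mathcal D_\Gamma$ be strongly hyperbolic and scaled to have growth rate $1$. If every maximal component of some Cannon coding is regular, then $\eta$ extends to a half-plane $\{\operatorname{Re}s>1-\varepsilon\}$ as in Theorem 1.2(2), and the conclusion of Theorem 1.1 holds.*

The proofs have four steps.

1. Fomin's identity [Fo] expresses cross ratios of $G$ through pairs of disjoint loop-erased paths. In the plane only one pairing contributes, so the cross ratio is a positive measure. This is the positivity familiar from circular planar networks [CIM].
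2. We prove that this measure is doubling. The argument follows the pattern of Lawler's separation lemmas [La1]. It closes because detours in $\mathbb H^2$ are superexponentially expensive, a fact also exploited by Gouëzel and Lalley [GL].
3. We run Dolgopyat's cancellation argument in a metric built from the cross ratio itself. Metrics defined by sizes of cylinders appear in work of Stoyanov [St], and scales adapted to the temporal distance in work of Tsujii and Zhang [TZ].
4. For meromorphy, we let the coding act on spaces of harmonic functions by compact projective maps. We then use transfer operators on holomorphic functions, as in Ruelle [Ru] and Mayer [Ma].

Section 2 contains preliminaries and Section 3 carries out the first two steps. The theorems above are proved in Section 4, and the two applications below in Section 5.

### 1.1. Exponential mixing of the Mineyev flow

By Cantrell and Tanaka [CT], the Mineyev flow of a strongly hyperbolic metric is coded by a suspension flow over any maximal component of a Cannon coding. Cantrell [Ca] showed that this suspension is weak mixing when the length spectrum is non-arithmetic.

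**Theorem 1.4.** *For the Green metric of a planar walk, this suspension flow has exponential decay of correlations for Hölder observables, with respect to its measure of maximal entropy.*

### 1.2. Free products

The hypothesis "not virtually free", which suffices for the asymptotic in [Ca], does not suffice for a power saving.

**Proposition 1.5.** *Let $\Gamma=A*B$ with $A,B$ non-trivial, and let $\mu$ be a walk supported on $A\cup B$. Then $\eta$ has poles $s_n$ with $\operatorname{Re}s_n\to1$ and $\operatorname{Im}s_n\to\infty$. In particular the conclusion of Theorem 1.1 fails.*

**Remark 1.6.** We do not know whether Theorem 1.1 holds for non-planar walks on one-ended groups. The two pairings in Fomin's identity then compete, and we cannot exclude cancellation between them.

## 2. Preliminaries

The letters $C,c$ denote positive constants that may change from line to line. We write $\asymp$ for equality up to such factors.

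### 2.1. Green functions

Fix a finite symmetric generating set $S\supset\operatorname{supp}\mu\setminus\{o\}$, with equality in the planar case. Write $|x|_S$ for word length and $(x|y)$ for the corresponding Gromov product at $o$. The Markov operator $P$ has norm $\rho<1$ on $\ell^2(\Gamma)$, because $\Gamma$ is non-amenable. We use the following facts.

**(G1)** $G(x,z)G(z,y)\le G(o,o)G(x,y)$. Moving one argument of $G$ along an edge changes it by a bounded factor.

**(G2)** $G$ is the kernel of the bounded operator $(I-P)^{-1}$, and $\sum_{|z|_S\ge n}G(o,z)^2\le C\rho^{2n}$.

**(G3)** If $z$ is within distance $R$ of a geodesic from $x$ to $y$, then $G(x,y)\le C_RG(x,z)G(z,y)$.

**(G4)** There is $\theta\in(0,1)$ such that, if $(x|y),(x|y'),(x'|y),(x'|y')\le R$, then
$$\left|\frac{G(x,y)G(x',y')}{G(x,y')G(x',y)}-1\right|\le C_R\,\theta^{(x|x')}.$$

The first two are elementary. The last two are the Ancona and strong Ancona inequalities [An, Go]. The Green metric has growth rate $1$ [BHM].

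Property (G4) holds with $e^{-d}$ in place of $G$ for every strongly hyperbolic $d\in\mathcal D_\Gamma$. It shows that, for boundary points with $\{\xi,\xi'\}\cap\{\zeta,\zeta'\}=\emptyset$, the *cross ratio*
$$[\xi,\xi';\zeta,\zeta']=\lim\big(d(x,y')+d(x',y)-d(x,y)-d(x',y')\big)$$
exists as $x,x',y,y'$ tend to $\xi,\xi',\zeta,\zeta'$. It is continuous and $\Gamma$-invariant. It is additive in each pair and symmetric under exchanging the pairs.

We also use the following theorem of [Ca]. *If $d\in\mathcal D_\Gamma$ is strongly hyperbolic of growth rate $1$, and its translation lengths lie in no discrete subgroup of $\mathbb R$, then $\eta$ is analytic on a neighbourhood of $\{\operatorname{Re}s\ge1\}$, except for a simple pole with positive residue at $1$.*

### 2.2. Cannon's coding

A Cannon coding [GH] is a finite directed graph with edges labelled by $S$ and an initial vertex $*$ from which every vertex can be reached. Every path spells a geodesic word, and the paths from $*$ are in bijection with $\Gamma$. We write $|w|$ for the length of a path $w$ and $\bar w$ for the element it spells. There is an empty path $\emptyset_q$ at each vertex $q$.

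Let $\widehat\Sigma$ be the space of finite and infinite paths. Two distinct paths from the same vertex are at distance $\theta^n$ if their longest common prefix has length $n$. Paths from different vertices are at distance $1$. Let $F_\theta$ be the space of Lipschitz functions, with seminorm $|f|_\theta$ and norm $\|f\|_\theta=\|f\|_\infty+|f|_\theta$.

Let $d$ be strongly hyperbolic of growth rate $1$. For an edge $e$ followed by a finite path $\beta$, put
$$\tau(e\beta)=d(o,\bar e\bar\beta)-d(o,\bar\beta).$$
By (G4), $\tau$ extends to infinite paths and is Lipschitz. Define
$$\mathcal L_sf(\beta)=\sum_e e^{-s\tau(e\beta)}f(e\beta),$$
where $e$ runs over the edges ending at the start of $\beta$. If $1_*$ is the indicator of the paths from $*$, then
$$\eta(s)=\sum_q\sum_{n\ge0}\mathcal L_s^n1_*(\emptyset_q)\qquad(\operatorname{Re}s>1).\tag{2.1}$$

For a strongly connected component $\mathcal C$, let $\Sigma_{\mathcal C}$ be the shift of infinite paths in $\mathcal C$. Let $\mathcal L_{s,\mathcal C}$ be the operator in which only edges of $\mathcal C$ are summed. The pressure $\mathrm P_{\mathcal C}$ of $-\tau$ on $\Sigma_{\mathcal C}$ is at most $0$, and $\mathcal C$ is *maximal* if it equals $0$. Birkhoff sums of $\tau$ grow linearly, so a single cycle is never maximal.

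For $s=a+ib$ with $|a-1|\le\frac12$ and $|b|\ge1$, we have the basic inequalities [PP]
$$\|\mathcal L^n_{s,\mathcal C}f\|_\infty\le CE^n\|f\|_\infty,\qquad |\mathcal L^n_{s,\mathcal C}f|_\theta\le CE^n\big(|b|\,\|f\|_\infty+\theta^n|f|_\theta\big),\tag{2.2}$$
where $E=\exp(\mathrm P_{\mathcal C}+C|a-1|)$. They hold on $\Sigma_{\mathcal C}$, and also on the set of all paths starting in $\mathcal C$.

### 2.3. Temporal distances

Fix a component $\mathcal C$. A *future* is an element of $\Sigma_{\mathcal C}$, and a *past* is a left-infinite path $\alpha=\cdots\alpha_{-2}\alpha_{-1}$ in $\mathcal C$. For futures $\beta,\beta'$ that can follow $\alpha$, put
$$\Phi_\alpha(\beta,\beta')=\sum_{k\ge1}\big(\tau(\alpha_{-k}\cdots\alpha_{-1}\beta)-\tau(\alpha_{-k}\cdots\alpha_{-1}\beta')\big).$$
The differences $\Phi_\alpha-\Phi_{\alpha'}$ are the *temporal distances*. For a finite path $w$ in $\mathcal C$, define
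$$\Delta(w)=\max\big|\Phi_\alpha(w\beta,w\beta')-\Phi_{\alpha'}(w\beta,w\beta')\big|,$$
where the maximum is over all admissible $\alpha,\alpha',\beta,\beta'$. It follows from the definition that $\Delta(uwv)\le\Delta(w)$.

Pasts and futures spell geodesic rays from $o$, with endpoints $\alpha_-$ and $\beta_+$. Telescoping gives
$$\Phi_\alpha(w\beta,w\beta')-\Phi_{\alpha'}(w\beta,w\beta')=-[\alpha_-,\alpha'_-;\bar w\beta_+,\bar w\beta'_+].\tag{2.3}$$

**Definition 2.1.** The component $\mathcal C$ is *regular* if there are $c,C>0$ and $\vartheta\in(0,1)$ such that
$$\Delta(we)\ge c\,\Delta(w)>0\qquad\text{and}\qquad\Delta(uwv)\le C\vartheta^{|u|+|v|}\Delta(w)$$
for all paths $we$ and $uwv$ in $\mathcal C$, where $e$ is an edge.

A regular component has arbitrarily small non-zero temporal distances. Hence $\tau$ is not cohomologous to a constant plus a function with values in a discrete subgroup of $\mathbb R$. By Livšic's theorem [PP], the translation lengths of $d$ then lie in no discrete subgroup.

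### 2.4. Loop-erased paths

For a path $\gamma$ in the Cayley graph, let $\mu(\gamma)$ be the product of its step probabilities. For $\Omega\subset\Gamma$, let $G_\Omega(x,y)$ be the total weight of the paths from $x$ to $y$ inside $\Omega$. For $V=\{v_1,\dots,v_n\}\subset\Omega$, put
$$F_\Omega(V)=\prod_{i}G_{\Omega\setminus\{v_1,\dots,v_{i-1}\}}(v_i,v_i),\qquad F=F_\Gamma .$$
This product does not depend on the ordering. The paths in $\Omega$ whose loop erasure is a given simple path $\gamma$ have total weight $\mu(\gamma)F_\Omega(\gamma)$. Both facts can be found in [La2].

Clearly $F_\Omega\ge1$, $F_\Omega$ increases with $\Omega$, and $F_\Omega(V\sqcup V')=F_\Omega(V)F_{\Omega\setminus V}(V')$. Consequently $F(V\cup V')\le F(V)F(V')$.

For a simple path, and for a pair of vertex-disjoint simple paths, put
$$W(\gamma)=\mu(\gamma)F(\gamma),\qquad W(\gamma,\gamma')=\mu(\gamma)\mu(\gamma')F(\gamma\cup\gamma').$$
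The facts above give two rules.

**(Cutting.)** If paths are cut into pieces, $W$ is at most the product of the weights of the pieces. The initial pieces of a pair may be kept together as a pair. The simple paths from $u$ to $v$ have total weight $G(u,v)$. Those of length at least $n$ have total weight at most $\sum_{j\ge n}P^j(u,v)$.

**(Gluing.)** Let $\gamma,\gamma'$ be a disjoint pair ending at $q,q'$. Let $\Omega,\Omega'$ be disjoint sets that meet $\gamma\cup\gamma'$ only in $q$ and $q'$ respectively. Then the extensions of the pair inside $\Omega,\Omega'$ to vertices $y,y'$ have total weight at least
$$W(\gamma,\gamma')\,G_\Omega(q,y)\,G_{\Omega'}(q',y')\,/\,G(o,o)^2 .$$

Let $Z_\parallel$ be the total weight of disjoint pairs joining $x$ to $y$ and $x'$ to $y'$. Let $Z_\times$ be the same quantity with $y,y'$ exchanged. Fomin's identity [Fo], valid in any graph, states that
$$G(x,y)G(x',y')-G(x,y')G(x',y)=Z_\parallel-Z_\times.\tag{2.4}$$

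## 3. Structural results for planar walks

In this section $\mu$ is planar, and we identify $\Gamma$ with the vertex set of the drawing in $\mathbb H^2$. By the Morse lemma, (G3) applies to hyperbolic geodesics. Arcs of $\partial\mathbb H^2$ are measured by visual angle from $o$.

**Proposition 3.1.** *Every component that contains a cycle, and is not a single cycle, is regular.*

We deduce this from two lemmas. Let $I,J$ be disjoint closed arcs with endpoints $\xi,\xi'$ and $\zeta,\zeta'$, labelled so that the geodesics $\xi\zeta$ and $\xi'\zeta'$ do not cross. Put
$$\omega(I\times J)=[\xi,\xi';\zeta,\zeta'].$$

**Lemma 3.2.** *Let $x,x',y,y'$ tend to $\xi,\xi',\zeta,\zeta'$ along geodesic rays of the Cayley graph. Then*
$$\frac{Z_\parallel+Z_\times}{G(x,y)G(x',y')}\longrightarrow1-e^{-\omega(I\times J)}.$$
*In particular $\omega\ge0$, and $\omega$ is monotone in each arc.*

**Lemma 3.3.** *There are constants $Y,k,c>0$ with the following property. For any isometric identification of $\mathbb H^2$ with the upper half-plane, the numbers*
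$$\omega_t=\omega\big([-1,1]\times\{|\zeta|\ge Ye^t\}\big)$$
*satisfy $\omega_{t+1}\ge c\,\omega_t>0$ for all integers $t>k$.*

*Proof of Proposition 3.1.* Fix $\varepsilon>0$, an arc $I$, and a point $\zeta_0$ at distance at least $\varepsilon$ from $I$. Choose coordinates with $I=[-1,1]$ and $\zeta_0=\infty$. A point at small visual distance $r$ from $\zeta_0$ then has modulus $\asymp1/(r|I|)$, with constants depending only on $\varepsilon$.

By Lemma 3.3, tripling a small arc centred at $\zeta_0$ multiplies its $\omega(I\times\cdot)$-mass by a bounded factor. So adjacent arcs of equal length, at distance at least $\varepsilon$ from $I$, have comparable positive masses. For long arcs this follows by subdividing. Repeated halving now gives $B=B(\varepsilon)$ such that
$$B^{-1}\Big(\frac{|J'|}{|J|}\Big)^{B}\le\frac{\omega(I\times J')}{\omega(I\times J)}\le B\Big(\frac{|J'|}{|J|}\Big)^{1/B}\tag{3.1}$$
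whenever $J'\subset J$ and $\operatorname{dist}(I,J)\ge\varepsilon$.

Let $\mathcal P_q$ and $\mathcal F_q$ be the compact sets of endpoints of pasts and of futures at a vertex $q$ of $\mathcal C$. A past followed by a future is a geodesic through $o$. Hence these two sets are at distance at least some $\varepsilon_0>0$. Each has at least two points: otherwise the exponentially many elements spelled by paths into or out of $q$ would lie near a single ray.

Let $w$ be a long path from $q$ to $q'$, and let $J_w$ be the shortest arc containing $\bar w\mathcal F_{q'}\subset\mathcal F_q$. The set $\mathcal F_{q'}$ makes a definite angle with the direction of $\bar w^{-1}$. So the derivative of $\bar w$ on it is $\asymp e^{-d_{\mathbb H}(o,\bar w)}$, and
$$|J_w|\asymp e^{-d_{\mathbb H}(o,\bar w)}.$$
Let $I_w$ be the shortest arc containing $\mathcal P_q$ and disjoint from $J_w$. Then $\operatorname{dist}(I_w,J_w)\ge\varepsilon_0/2$. By (2.3) and monotonicity,
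$$\Delta(w)=\omega(I_w\times J_w).$$

For an extension $wv$ we have $I_{wv}=I_w$ and $J_{wv}\subset J_w$. The Morse lemma gives $|J_{wv}|/|J_w|\asymp e^{-d_{\mathbb H}(o,\bar v)}$. Thus (3.1) yields
$$\Delta(we)\ge c\Delta(w)>0,\qquad\Delta(wv)\le C\vartheta^{|v|}\Delta(w).$$
Exchanging pasts and futures gives $\Delta(uw)\le C\vartheta^{|u|}\Delta(w)$. The finitely many short paths have $\Delta>0$, because they have long extensions. They are therefore covered after changing the constants. ∎

*Proof of Lemma 3.2.* Attach to each of the four vertices the remaining tail of its ray. The four tails are eventually disjoint.

In a pair counted by $Z_\times$, the two extended paths have linked endpoints. By planarity they share a vertex. So one of the original paths meets a tail attached to the other.

Suppose the path from $x$ to $y'$ meets the tail of $x'$ or of $y$ at $z$. By (G3) and (G1),
$$G(x,z)G(z,y')\le CG(x,o)G(o,z)^2G(o,y')\le CG(x,y')G(o,z)^2,$$
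where $C$ depends on the four boundary points. The other case is symmetric. The cutting rule now gives
$$Z_\times\le CG(x,y')G(x',y)\sum_{z\in\text{tails}}G(o,z)^2 .$$
The sum tends to $0$ by (G2), and the lemma follows from (2.4). ∎

### 3.1. Separating two paths

It remains to prove Lemma 3.3. All constants below are independent of the choice of coordinates.

By cocompactness there is $L\ge1$ such that edges have hyperbolic diameter at most $L$ and every compact unit speed curve $\sigma$ is *tracked* by a simple edge path $v_0,\dots,v_n$. This means that there are times $t_0\le\dots\le t_n$ with
$$d_{\mathbb H}(v_i,\sigma(t_i))\le L,\qquad j-i\le L(1+t_j-t_i)\quad(i\le j),$$
and that $v_0,v_n$ are within $L$ of the ends of $\sigma$. To obtain such a path, join nearby vertices along $\sigma$ and erase loops.

We use three elementary facts about the upper half-plane.

- The functions $\log|z|$ and $\log\operatorname{Im}z$ are $1$-Lipschitz.
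- A point within $L$ of $X+iu$ has real part within $e^Lu$ of $X$.
- A geodesic from $\{|z|\le r\}$ to $\{|z|\ge2r\}$ passes within a bounded distance of $ir$.

**Lemma 3.4.** *There is $\varepsilon_1>0$ with the following property. Let $O=\{|z-\zeta|<r\}$ with $\zeta\in\mathbb R$, and let $v$ be a vertex within $L$ of $\zeta+i\varepsilon_1r$. Then $G_O(v,y)\ge\frac12G(v,y)$ for all vertices $y$ with $|y-\zeta|\le\varepsilon_1r/2$.*

*Proof.* For $z\notin O$, the geodesic from $z$ to $y$ passes within a distance of $v$ that is bounded independently of $\varepsilon_1$. So
$$G(v,y)-G_O(v,y)\le\sum_{z\notin O}G(v,z)G(z,y)\le CG(v,y)\sum_{z\notin O}G(v,z)^2.$$
The last sum tends to $0$ with $\varepsilon_1$, by (G2). ∎

*Proof of Lemma 3.3.* Fix an integer $k$ with $e^{3L-k}\le1/8$. Fix $K>10e^{5L}$ and $Y=K+4e^{L+1}$.

Let $U_t=\{|z|<e^t\}$, and let $c_t$ be a vertex within $L$ of $ie^t$. For vertices $x,x'$ near $-1,1$ and $t\ge1$, define
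$$A_t=\sum_{(\gamma,\gamma')}W(\gamma,\gamma')\,\frac{G(q,c_t)\,G(q',c_t)}{G(x,c_t)\,G(x',c_t)} .$$
The sum is over disjoint simple paths from $x$ and $x'$ whose last vertices $q,q'$ are their only vertices outside $U_t$. For $y,y'$ near $-Ye^t,Ye^t$, put
$$Z_t=\frac{Z_\parallel+Z_\times}{G(x,y)G(x',y')}.$$

We claim that there are constants $C_1,R_0$ such that
$$Z_t\le C_1A_{t+1}\qquad(t\ge1),\tag{I}$$
$$A_t\le C_1^t\quad(t\ge1),\qquad\qquad Z_t\ge C_1^{-1}\quad(1\le t\le k),\tag{II}$$
$$Z_t\ge e^{-C_1R}\big(A_t-C_1\rho^{\,e^R/C_1}A_{t-k}\big)\qquad(t>k,\ R\ge R_0).\tag{III}$$
Each inequality is asserted when $x,x',y,y'$ are close enough to their limits, depending on $t$ and $R$.

*The claim implies the lemma.* Let the four points tend to the boundary along rays. Pass to a subsequence along which $A_t\to a_t$ for every integer $t\geq1$. By Lemma 3.2, $Z_t\to z_t=1-e^{-\omega_t}$. The numbers $\omega_t$ are bounded by (G3), so $z_t\asymp\omega_t$.

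Put $M=2C_1^{k+2}e^{C_1R}$, and fix $R$ so large that
$$C_1\rho^{\,e^R/C_1}M^k\le\tfrac12 .$$
This is possible because the first factor decays doubly exponentially in $R$.

We show by induction that $a_{t+1}\ge a_t/M$ and $a_{t+1}>0$. For $t\le k$ this follows from (I) and (II). For $t>k$, the induction hypothesis gives $a_{t-k}\le M^ka_t$. Then (III) and (I) give
$$C_1a_{t+1}\ge z_t\ge\tfrac12e^{-C_1R}a_t,$$
which completes the induction. The same inequalities give $z_{t+1}\ge\frac12e^{-C_1R}a_{t+1}\ge z_t/M>0$.

*Proof of (I).* Cut both paths at their first exits $q,q'$ from $U_{t+1}$. Since $|q|\le e^{t+1+L}$, (G3) gives $G(q,y)\le CG(q,c_{t+1})G(c_{t+1},y)$. The same holds for the other endpoints. Now use the cutting rule and (G1).

*Proof of (II).* By (G3) and (G2),
$$\sum_{q\notin U_t}G(x,q)G(q,c_t)\le CG(x,c_0)\sum_qG(c_0,q)G(q,c_t)\le CG(x,c_0).$$
With (G1) this bounds $A_t$.

For the lower bound let $\Omega^\pm=\{\pm\operatorname{Re}z>0\}$. Then $Z_\parallel\ge G_{\Omega^-}(x,y)G_{\Omega^+}(x',y')$ by §2.4. Apply Lemma 3.4 to half-discs of radius $\frac12$ about $-1$ and $-Ye^t$. Join the two resulting vertices by a path of bounded length in $\Omega^-$. This gives $G_{\Omega^-}(x,y)\ge cG(x,y)$, and the same argument applies in $\Omega^+$.

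*Proof of (III).* Rescale so that $U_t$ is the unit half-disc, and put $h=e^{-R}$. Let $\mathfrak r$ be a simple path tracking the horizontal segment from $-1+ih$ to $1+ih$. It is drawn inside the *band*
$$he^{-2L}\le\operatorname{Im}z\le he^{2L}.$$
We may assume that $x,x'$ lie below the band. Planarity gives the following.

$(\ast)$ *An edge path that goes from below the band to above it, and satisfies $|\operatorname{Re}z|\le\frac12$ inside the band, shares a vertex with $\mathfrak r$.*

Call a path counted in $A_t$ *good* if it reaches $\mathfrak r$ before leaving the strip $|\operatorname{Re}z|\le\frac14$. Write $A_t=A^{\rm good}+A^{\rm bad}$, where $A^{\rm good}$ comes from the pairs in which both paths are good.

*Bad pairs.* Suppose $\gamma$ is not good. By $(\ast)$ it does leave the strip, and until then its vertices have height at most $he^{2L}$. Each of these steps changes the real part by at most $e^{3L}h$.

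Let $p$ be the first exit of $\gamma$ from $U_{t-k}$, and $u$ its first exit from $U_{t-k+2L}$. Then $2|p|\le|u|\le\frac18$. So $\gamma$ takes at least $n=\lfloor e^{R-3L}/8\rfloor$ steps after $u$.

Cut $\gamma$ at $p$, at $u$, and $n$ steps after $u$. By (G3), $G(p,u)\le CG(p,c_{t-k})G(c_{t-k},u)$. Hence the part of $\gamma$ after $p$, together with the factor $G(q,c_t)$, contributes at most
$$CG(p,c_{t-k})\sum_{u,v,q}G(c_{t-k},u)\sum_{j\ge n}P^j(u,v)\,G(v,q)\,G(q,c_t)\le C\rho^n\,G(p,c_{t-k}).$$
Here we used the operator norms of $P$ and $G$ on $\ell^2(\Gamma)$. The same bound with $n=0$ applies to the other path. Since $G(x,c_t)\asymp G(x,c_{t-k})$, we obtain
$$A^{\rm bad}\le C\rho^{\,n}A_{t-k}.\tag{3.2}$$

*Good pairs.* Cut both paths at their first vertices on $\mathfrak r$. Let $\mathcal G$ be the set of initial pairs obtained in this way. Since $\sum_zG(q,z)G(z,c_t)\le C$ for every $q$,
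$$A^{\rm good}\,G(x,c_t)\,G(x',c_t)\le C\sum_{\mathcal G}W(\gamma,\gamma').\tag{3.3}$$

Fix a pair in $\mathcal G$ with vertex set $V$. Name its endpoints $q,q'$ so that $q$ precedes $q'$ on $\mathfrak r$. We will extend the pair to $y,y'$ at cost $e^{-CR}$.

Consider two paths, which we call *lanes*, tracking the segments
$$u\mapsto\operatorname{Re}q-Ku+iu\qquad\text{and}\qquad u\mapsto\operatorname{Re}q'+Ku+iu,\qquad he^{-4L}\le u\le1 .$$
Each has $O(R)$ steps and, by $(\ast)$, meets $\mathfrak r$. By the choice of $K$, the vertices of the left lane satisfy $\operatorname{Re}z<\operatorname{Re}q-2e^Lh$. Those of the right lane satisfy $\operatorname{Re}z>\operatorname{Re}q'+2e^Lh$.

Along $\mathfrak r$, the real part of a later vertex is at least that of an earlier one minus $2e^Lh$. It follows that the lanes are disjoint. It also follows that the left lane meets $\mathfrak r$ only before $q$, and the right lane only after $q'$. These meetings occur within $O(1)$ steps of $q$ and $q'$.

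Let $\lambda$ be the following path from $q$. It runs backwards along $\mathfrak r$ to the last vertex at which the left lane meets $\mathfrak r$. It then follows that lane to its top. Finally it takes boundedly many steps in $\{\operatorname{Re}z<-1\}$ to the vertex $v$ that Lemma 3.4 provides for $O=\{|z+Y|<1\}$. Define $\lambda'$ and $O'$ symmetrically. The sets $\Omega=\lambda\cup O$ and $\Omega'=\lambda'\cup O'$ are disjoint.

We check that $\Omega\cap V=\{q\}$. We have $V\cap\mathfrak r=\{q,q'\}$ and $V\subset\{|\operatorname{Re}z|\le\frac14\}$. So it suffices to consider the lane after its last visit to $\mathfrak r$. Suppose this part met $V$. Following $\gamma$ or $\gamma'$ to the meeting point, and then the lane to its top, would give a path avoiding $\mathfrak r$. This contradicts $(\ast)$. In the same way $\Omega'\cap V=\{q'\}$.

By Lemma 3.4 and (G1),
$$G_\Omega(q,y)\ge\mu(\lambda)G_O(v,y)\ge e^{-CR}G(c_t,y),$$
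and similarly in $\Omega'$. Different pairs in $\mathcal G$ have different extensions, since the initial pair is recovered by cutting at $\mathfrak r$. The gluing rule therefore gives
$$Z_\parallel+Z_\times\ge e^{-CR}\,G(c_t,y)\,G(c_t,y')\sum_{\mathcal G}W(\gamma,\gamma').$$
By (3.3) and (G3), $Z_t\ge e^{-CR}A^{\rm good}$. Together with (3.2), this proves (III). ∎

## 4. Proofs of main results

### 4.1. A Dolgopyat estimate

Here $\Gamma$ is any non-elementary hyperbolic group, and $d$ is strongly hyperbolic of growth rate $1$.

**Proposition 4.1.** *Let $\mathcal C$ be a regular maximal component. There are $\varepsilon,A,C,b_0>0$ and $\lambda<1$ such that*
$$\|\mathcal L^n_{a+ib,\mathcal C}\|\le C|b|^A\lambda^n\quad\text{on }F_\theta(\Sigma_{\mathcal C})$$
*whenever $|a-1|\le\varepsilon$, $|b|\ge b_0$ and $n\ge0$.*

*Proof.* **Step 1: normalisation.** Choose a past $\alpha_q$ and a future $\beta_q$ at each vertex $q$. For $\beta$ starting at $q$, put $h(\beta)=\Phi_{\alpha_q}(\beta,\beta_q)$. Then $h\in F_\theta$.

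We replace $\tau$ by $\tilde\tau=\tau+h-h\circ\sigma$, where $\sigma$ is the shift. This conjugates the operator and changes norms by a factor $O(b^2)$. For a path $u$ from $p$ to $q$, let $\tau_u(\beta)$ be the Birkhoff sum of $\tilde\tau$ of length $|u|$ at $u\beta$. Then
$$\tau_u(\beta)-\tau_u(\beta')=\Phi_{\alpha_pu}(\beta,\beta')-\Phi_{\alpha_q}(\beta,\beta').\tag{4.1}$$

For distinct futures from the same vertex, put $D(\beta,\beta')=\Delta(w)$, where $w$ is their longest common prefix. By (4.1) and regularity,
$$|\tau_u(\beta)-\tau_u(\beta')|\le D(\beta,\beta'),\qquad D(u\beta,u\beta')\le C\vartheta^{|u|}D(\beta,\beta').$$

Let $\psi>0$ be the fixed function of the operator at $s=1$. It is a limit of Cesàro averages of the iterates of the function $1$. Hence $\log\psi$ is $1$-Lipschitz for $D$. Put
$$p_u(\beta)=e^{-\tau_u(\beta)}\psi(u\beta)/\psi(\beta).$$
These weights sum to $1$ over the paths $u$ of any given length. They satisfy $p_u\ge c^{|u|}$, and $\log p_u$ is $3$-Lipschitz for $D$. It suffices to bound
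$$M_s^nf(\beta)=\sum_{|u|=n}p_u(\beta)\,e^{-(s-1)\tau_u(\beta)}f(u\beta).$$

Let $m$ be the Gibbs probability measure preserved by $M_1$, and write $\|\cdot\|_2$ for the norm of $L^2(m)$. Cylinders satisfy $m[wv]\ge c^{|v|}m[w]$.

**Step 2: cells.** Let $|b|$ be large. A *cell* is a cylinder $[w]$ for which $w$ is minimal, in the prefix order, subject to $|b|\Delta(w)\le\frac12$. The cells partition $\Sigma_{\mathcal C}$. By the lower bound in Definition 2.1, every cell satisfies
$$c\le|b|\Delta(w)\le\tfrac12.\tag{4.2}$$
If $[w]$ is a cell, then each $[uw]$ lies in a single cell.

Let $Vf(\beta)$ be $|b|^{-1}$ times the $D$-Lipschitz constant of $f$ on the cell containing $\beta$. Take $s=1+ib$ and $g=M_s^Nf$, where $N$ will be chosen later. In Steps 2 and 3, constants are independent of $N$ and $b$.

On each cell $[w]$, the weight $p_u$ is constant up to a bounded factor. The function $\beta\mapsto Vf(u\beta)$ is constant there, and for $\beta,\beta'\in[w]$,
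$$|f(u\beta)-f(u\beta')|\le C\vartheta^N|b|D(\beta,\beta')\,Vf(u\beta).\tag{4.3}$$
Therefore $Vg\le CM_1^N(|f|+\vartheta^NVf)$, which gives
$$\|Vg\|_2\le C_0\|f\|_2+C_0\vartheta^N\|Vf\|_2.\tag{4.4}$$

**Step 3: cancellation.** Fix $N_0$ so that the factor $C\vartheta^{N_0}$ in Definition 2.1 is at most $\frac18$. Let $N\ge N_0$.

Given a cell $[w]$, choose two pasts and two futures that realise $\Delta(w)$. Let $u_1,u_2$ be the last $N_0$ edges of the pasts, and $v_1,v_2$ the first $N_0$ edges of the futures. Changing any one of the four beyond these edges changes the temporal distance by at most $\Delta(w)/8$.

Let $\mathcal U_i$ be the set of paths of length $N$ that end with $u_i$. By (4.1) and (4.2),
$$c\le|b|\,\big|\tau_u(\beta_1)-\tau_{u'}(\beta_1)-\tau_u(\beta_2)+\tau_{u'}(\beta_2)\big|\le\tfrac12\tag{4.5}$$
for all $u\in\mathcal U_1$, $u'\in\mathcal U_2$ and $\beta_i\in[wv_i]$. Moreover $\sum_{u\in\mathcal U_i}p_u=p_{u_i}\ge c$.

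Put $z_u(\beta)=e^{-ib\tau_u(\beta)}f(u\beta)$, so that $g=\sum_up_uz_u$. Define
$$Q=\sum_up_u|z_u|^2,\qquad \mathcal E=\vartheta^{2N}M_1^N\big((Vf)^2\big),$$
$$\mathrm{Var}=Q-|g|^2=\sum_up_u|z_u-g|^2=\tfrac12\sum_{u,u'}p_up_{u'}|z_u-z_{u'}|^2 .$$

For complex numbers $X,X'$ and real $\varphi_1,\varphi_2$ with $c\le|\varphi_1-\varphi_2|\le\frac12$, we have
$$|X'|\le C\big(|X-e^{i\varphi_1}X'|+|X-e^{i\varphi_2}X'|\big).$$
So (4.5) and (4.3) give, for $u\in\mathcal U_1$ and $u'\in\mathcal U_2$,
$$|z_{u'}(\beta_1)|\le C\sum_{i=1,2}|z_u(\beta_i)-z_{u'}(\beta_i)|+C\vartheta^N\big(Vf(u\beta_1)+Vf(u'\beta_1)\big).$$
Square this, multiply by $p_u(\beta_1)p_{u'}(\beta_1)$, and sum. We obtain
$$\sum_{u'\in\mathcal U_2}p_{u'}|z_{u'}|^2(\beta_1)\le C\big(\mathrm{Var}(\beta_1)+\mathrm{Var}(\beta_2)+\mathcal E(\beta_1)\big).$$

We also have $p_{u_2}|g|^2\le2\sum_{\mathcal U_2}p_{u'}|z_{u'}|^2+2\,\mathrm{Var}$. So the same bound holds for $Q(\beta_1)=|g(\beta_1)|^2+\mathrm{Var}(\beta_1)$. By (4.3), for every $\beta\in[w]$,
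$$Q(\beta)\le C\big(\mathrm{Var}(\beta_1)+\mathrm{Var}(\beta_2)+\mathcal E(\beta)\big).$$

Average over $\beta_i\in[wv_i]$, using $m[wv_i]\ge c\,m[w]$. Then integrate over $\beta$ and sum over the cells. This gives
$$\|f\|_2^2\le C\big(\|f\|_2^2-\|g\|_2^2\big)+C\vartheta^{2N}\|Vf\|_2^2 .$$
Hence, after enlarging $C_0$, there is $c_0>0$ independent of $N$ and $b$ such that
$$\|g\|_2\le(1-2c_0)\|f\|_2+C_0\vartheta^N\|Vf\|_2.\tag{4.6}$$

**Step 4: conclusion.** Put $\|f\|_*=\|f\|_2+(c_0/C_0)\|Vf\|_2$. By (4.4) and (4.6), we can fix $N$ so that $M^N_{1+ib}$ has norm at most $1-c_0$ for $\|\cdot\|_*$.

Replacing $1$ by $a$ multiplies $p_u$ by $e^{-(a-1)\tau_u}$. This factor differs from $1$ by a function whose supremum and $D$-Lipschitz constant are $O_N(|a-1|)$. The estimate of Step 2 shows that the operator changes by $O_N(|a-1|)$ in norm. So for small $\varepsilon$ there is $\lambda_1<1$ with
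$$\|M_s^nf\|_2\le C\lambda_1^n\|f\|_* .$$

Now let $f\in F_\theta$. Choose $f_j$, constant on cylinders of length $j$, with $\|f-f_j\|_\infty\le\theta^j\|f\|_\theta$. Since $\Delta(w)\ge c^{|w|+1}$, we have $\|f_j\|_*\le C^{j+1}\|f\|_\theta$. Take $j$ to be a small multiple of $n$, and apply (2.2) to $f-f_j$. After decreasing $\varepsilon$, we obtain
$$\|M_s^nf\|_2\le C\lambda_2^n\|f\|_\theta,\qquad\lambda_2<1 .$$

Every $\phi\in F_\theta$ satisfies $\|\phi\|_\infty\le\theta^j|\phi|_\theta+C^{j+1}\|\phi\|_2$ for all $j$. Apply this to $\phi=M_s^nf$, again with $j$ a small multiple of $n$, and use (2.2). After decreasing $\varepsilon$ once more,
$$\|M_s^nf\|_\infty\le C|b|\lambda_3^n\|f\|_\theta,\qquad\lambda_3<1 .$$
Finally, apply (2.2) to $M_s^n(M_s^nf)$ to bound the Lipschitz seminorm. ∎

### 4.2. Orbital counting

*Proof of Theorem 1.3.* We first extend Proposition 4.1 to functions on all paths that start in $\mathcal C$, including paths that stop or leave $\mathcal C$. Let $\beta$ be such a path, and let $\beta'\in\Sigma_{\mathcal C}$ start at the same vertex. For $u$ in $\mathcal C$ of length $n$,
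$$|\mathcal L^n_{s,\mathcal C}f(u\beta)|\le|\mathcal L^n_{s,\mathcal C}f(u\beta')|+\theta^n|\mathcal L^n_{s,\mathcal C}f|_\theta .$$
The first term depends only on the restriction of $f$ to $\Sigma_{\mathcal C}$, so Proposition 4.1 bounds it. The second is bounded by (2.2). Summing over $u$ bounds $\|\mathcal L^{2n}_{s,\mathcal C}f\|_\infty$, and (2.2) then bounds the seminorm. So the proposition holds on the larger space, with new constants. For non-maximal components the same bound follows directly from (2.2).

Decompose $F_\theta(\widehat\Sigma)$ according to the component in which a path starts. Then $\mathcal L_s$ is block triangular. Its diagonal blocks are the operators $\mathcal L_{s,\mathcal C}$, and its other blocks have norm $O(|b|)$. So $(1-\mathcal L_s)^{-1}$ is analytic and polynomially bounded for $|a-1|<\varepsilon$ and $|b|>b_0$. By (2.1), the same is true of $\eta$.

By §2.3, the theorem of [Ca] quoted in §2.1 applies. It covers the range $|b|\le b_0$, after decreasing $\varepsilon$. This proves the statement about $\eta$.

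For a large integer $j$ and any $a>1$,
$$N_j(T):=\sum_{d(o,x)<T}\frac{(T-d(o,x))^j}{j!}=\frac1{2\pi i}\int_{\operatorname{Re}s=a}\eta(s)\frac{e^{sT}}{s^{j+1}}\,ds .$$
Move the contour to $\operatorname{Re}s=1-\delta$, where $\delta=\varepsilon/2$. This gives $N_j(T)=Ce^T+O(e^{(1-\delta)T})$ with $C>0$.

The function $N_{j-1}$ is monotone. So it lies between the backward and forward difference quotients of $N_j$ with step $e^{-\delta T/2}$. Hence it satisfies the same estimate with $\delta/2$ in place of $\delta$. After $j$ such steps we reach $N_0=N$. ∎

*Proof of Theorems 1.1 and 1.2(2).* A maximal component is not a single cycle, so it is regular by Proposition 3.1. Apply Theorem 1.3. ∎

### 4.3. Meromorphic continuation

Now let $\mu$ be any walk on any non-elementary hyperbolic group. Let $\delta$ be a hyperbolicity constant for the word metric, and put $R=2\delta+5$. For a vertex $q$ of the coding, define
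$$\langle y\rangle_q=\sup\{(y|\bar w):w\text{ a finite path from }q\}.$$
This is a $1$-Lipschitz function of $y\in\Gamma$.

Let $\mathcal B_q$ be the Banach space of functions $f:\{\langle y\rangle_q\le R\}\to\mathbb C$ that satisfy $Pf(y)=f(y)$ whenever $\langle y\rangle_q\le R-1$, and for which
$$\|f\|=\sup_y|f(y)|/G(y,o)<\infty .$$
For a path $w$ from $q$ with $|w|>R$, put $K_w(y)=G(y,\bar w)/G(o,\bar w)$. Its pole lies outside the domain. By (G3), these functions form a bounded subset $\mathcal K_q$ of $\mathcal B_q$.

**Lemma 4.2.** *If $f\in\mathcal B_q$ and $\langle y\rangle_q,\langle y'\rangle_q\le\delta$, then*
$$\left|\frac{f(y)}{G(y,o)}-\frac{f(y')}{G(y',o)}\right|\le C\|f\|\,\theta^{(y|y')}.$$

*Proof.* Let $f_0$ equal $f$ on $\{\langle\cdot\rangle_q\le R-2\}$ and vanish elsewhere. Then $f_0\in\ell^2(\Gamma)$. Put $\phi=(I-P)f_0$, so that $f_0(y)=\sum_zG(y,z)\phi(z)$.

We have $|\phi(z)|\le C\|f\|G(z,o)$, and $\phi(z)=0$ unless $\langle z\rangle_q>R-3$. For such $z$, hyperbolicity gives $(y|z),(y'|z)\le2\delta$. By (G3) and (G4),
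$$\left|\frac{G(y,z)}{G(y,o)}-\frac{G(y',z)}{G(y',o)}\right|\le CG(o,z)\,\theta^{(y|y')}.$$
Multiply by $|\phi(z)|$, sum over $z$, and use (G2). ∎

*Proof of Theorem 1.2(1).* Let $\Omega_q$ be the open $\varepsilon$-neighbourhood of $\mathcal K_q$ in $\mathcal B_q$, where $\varepsilon=1/(2G(o,o))$.

Let $u$ be a path from $p$ to $q$ of length $N$, with $N$ large. If $\langle y\rangle_p\le R$, then $(\bar u^{-1}y\,|\,\bar u^{-1})\ge N-R$. Also $(\bar u^{-1}|\bar w)=0$ for every path $w$ from $q$. Hyperbolicity gives $\langle\bar u^{-1}y\rangle_q\le\delta$.

By (G1), every $f\in\Omega_q$ satisfies
$$\varepsilon\,G(\bar u^{-1},o)\le\operatorname{Re}f(\bar u^{-1})\le|f(\bar u^{-1})|\le C\,G(\bar u^{-1},o).\tag{4.7}$$
We can therefore define
$$T_uf(y)=\frac{f(\bar u^{-1}y)}{f(\bar u^{-1})}.$$
By (G3), this is a holomorphic map $\Omega_q\to\mathcal B_p$. It satisfies $T_uK_w=K_{uw}$.

With $\phi_f=f/G(\cdot,o)$, we can write
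$$T_uf(y)=K_u(y)\,\frac{\phi_f(\bar u^{-1}y)}{\phi_f(\bar u^{-1})}.$$
Lemma 4.2 now has two consequences. First, $\|T_uf-K_u\|\le C\theta^N$. Second, $T_u\Omega_q$ is precompact. Indeed, for each $n$, the group splits into finitely many sets on which $(y|y')\ge n$ for all distinct $y,y'$, so the Arzelà–Ascoli argument applies to the functions $\phi_f$.

Fix $N$ so that $\|T_uf-K_u\|\le\varepsilon/2$ and $|f(\bar u^{-1})|\le\frac12$ for all $u$ and $f$. Let $\mathcal H$ be the Banach space of bounded holomorphic functions on the disjoint union of the $\Omega_q$. Define
$$\mathcal T_s\Psi(f)=\sum_{u}f(\bar u^{-1})^s\,\Psi(T_uf)\qquad(f\in\Omega_q),$$
where the sum is over paths of length $N$ ending at $q$, and we use the principal branch.

By (4.7), $s\mapsto\mathcal T_s$ is an entire family of bounded operators. By Cauchy's estimates, the unit ball of $\mathcal H$ is uniformly Lipschitz on the compact closure of each $T_u\Omega_q$. So every $\mathcal T_s$ is compact. Moreover $\|\mathcal T_s\|\to0$ as $s\to+\infty$ along the real axis. By the analytic Fredholm theorem, $(1-\mathcal T_s)^{-1}$ is meromorphic on $\mathbb C$.

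Every path from $*$ of length greater than $R$ can be written uniquely as $u_1\cdots u_jw$, with $j\ge0$, $|u_i|=N$ and $R<|w|\le R+N$. We have $K_w(\bar u^{-1})=G(o,\bar u\bar w)/G(o,\bar w)$, so the weights telescope. For large real $s$ this gives
$$\eta(s)=\sum_{|x|_S\le R}e^{-sd(o,x)}+\sum_{R<|w|\le R+N}e^{-sd(o,\bar w)}\,\big[(1-\mathcal T_s)^{-1}1_{\Omega_*}\big](K_w).$$
Both sums are finite, so the right-hand side is meromorphic on $\mathbb C$. ∎

## 5. Applications: proofs

### 5.1. Exponential mixing

*Proof of Theorem 1.4.* Up to a constant rescaling of time, the flow of [CT] is the suspension over the two-sided shift of a maximal component $\mathcal C$, with a positive Hölder roof cohomologous to $\tau$. Its entropy is $1$. If $\mathcal C$ is periodic, we pass to the first return map to a cyclic class, which leaves the flow unchanged.

We use the following implication from [Do]. Consider a weak mixing suspension flow with Hölder roof over a mixing subshift of finite type. Suppose that its transfer operators satisfy $\|\mathcal L_s^n\|\le C|\operatorname{Im}s|^A\lambda^n$, with $\lambda<1$, for $\operatorname{Re}s$ near the entropy and $|\operatorname{Im}s|$ large. Then its measure of maximal entropy has exponential decay of correlations for Hölder observables.

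The component $\mathcal C$ is regular by Proposition 3.1. The flow is therefore weak mixing by §2.3 and [PP]. The operator bound is Proposition 4.1. ∎

### 5.2. Free products

*Proof of Proposition 1.5.* To reach $x$, the walk must visit every partial product of the normal form of $x$. So $d(o,x)$ is additive over syllables, and
$$\eta=\frac{(1+f_A)(1+f_B)}{1-f_Af_B},\qquad f_H(s)=\sum_{x\in H\setminus\{o\}}e^{-sd(o,x)}\quad(H=A,B).$$

Each of $f_A,f_B$ is either a finite sum or diverges at its abscissa of convergence [Co]. The abscissa of $\eta$ is $1$. It follows that both series converge absolutely in a half-plane containing $1$ in its interior, and that $f_A(1)f_B(1)=1$.

By Dirichlet's theorem on simultaneous approximation, there are $t_n\to\infty$ such that $f_H(s+it_n)\to f_H(s)$ uniformly near $s=1$, for $H=A,B$. By Hurwitz's theorem, $1-f_Af_B$ has zeros $s_n=1+it_n+o(1)$. The numerator does not vanish at $s_n$ for large $n$, so these points are poles of $\eta$.

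A power saving in $N(T)$ would make $\eta(s)-C/(s-1)$ analytic in a half-plane $\{\operatorname{Re}s>1-\kappa\}$. This is impossible. ∎
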